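\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{defn}{Definition}[section]
  \newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
  \newtheorem{example}{Example}[section]
\theoremstyle{remark}
  \newtheorem*{rem}{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\tr}{\on{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PB}{\mathit{PB}}

\title{Drinfeld categories and polar decomposition of braidings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
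We prove a converse to Drinfeld's construction of braided monoidal categories, with no formal parameter. Every braided rigid $C^*$-tensor category is the Knizhnik--Zamolodchikov deformation of a category with a unitary braiding. If the braiding is self-adjoint, the category is the Drinfeld category of a uniquely determined compact (super)group $G$ with an invariant element $t\in S^2\g$. This extends the Doplicher--Roberts theorem from compact groups to their $q$-deformations. We assume nothing about the fusion rules and we use no fiber functor.
\end{abstract}
\maketitle

\section{Introduction}

Drinfeld categories \cite{D1,D2} are braided monoidal categories built from a Lie algebra $\g$, an invariant element $t\in S^2\g$, and the Knizhnik--Zamolodchikov (KZ) equation. Quantized quasi-Poisson geometry takes place in them. Star products on quasi-Poisson manifolds \cite{AKM} are associative in a Drinfeld category \cite{EE}, and \v Severa and Valach \cite{SV} quantized $\g$-quasi-Poisson Lie groups to Hopf algebras in the same category. Over formal power series this choice of category is forced: Drinfeld proved that all quasitriangular quasi-Hopf deformations of $U\g$ come from his construction.

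Much less is known about a single braided category, given without a parameter. If it is a symmetric rigid $C^*$-tensor category, the theorem of Doplicher and Roberts \cite{DR} recovers a compact group from it; see \cite{P} for a survey of the braided version of this problem. The reconstruction theorems for quantum groups that we know of start from prescribed fusion rules and treat one Dynkin type at a time \cite{KW,TW,MPS}. Braidings of unitary fusion categories are automatically unitary \cite{Ga}, but this fails for categories with infinitely many simple objects, as quantum groups at real $q$ show.

In this work we show that Drinfeld's construction accounts for all the non-unitarity of a braiding. Let $c$ be any braiding of a rigid $C^*$-tensor category $\cC$. After an elementary normalization we take its polar decomposition
$$c_{X,Y}=\sigma_{X,Y}\circ\exp(t_{X,Y}/2).$$
The unitary part $\sigma$ is in general not a braiding of $\cC$. We prove that it is a braiding for a unique new associativity constraint, for which $t$ is an infinitesimal braiding and $\cC$ is the corresponding KZ deformation (Theorem \ref{thm:main}). If $c_{X,Y}^*=c_{Y,X}$ then $\sigma$ is symmetric, and we find that $\cC$ is the Drinfeld category of a compact group (Theorem \ref{thm:DR}). The Lie algebra $\g$ and the element $t$, which are the input of \cite{SV}, are thus recovered from the category alone. It also follows that a category without proper tensor subcategories has a non-unitary braiding only if it comes from a Drinfeld--Jimbo quantum group (Theorem \ref{thm:any}).

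The new associativity constraint is the solution of a Riemann--Hilbert problem on the sphere with three punctures. Such a problem need not be solvable in general. Ours is, because its jump matrices are positive; this mechanism goes back to Gohberg and Krein \cite{GK}, see also \cite{Z}. The pentagon equation then comes from the Riemann--Roch theorem on the moduli space $\overline M_{0,5}$. Flat bundles on these moduli spaces were used by Godfard \cite{Go} to construct Hodge structures for fusion categories, a case where our $t$ vanishes. We do not classify unitary braidings, and positivity is essential for our method.

\section{Braidings of $C^*$-tensor categories}

By a \emph{unitary tensor category} we mean an essentially small $C^*$-tensor category with a simple unit, direct sums and subobjects, in which every object has a conjugate \cite{NT2}. It is semisimple, its Hom spaces are finite-dimensional, and its associativity constraint is unitary. We may suppose that it is strict. A \emph{tensor subcategory} is a full subcategory closed under tensor products, conjugates, sums and subobjects. Braidings are not required to be unitary.

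\begin{defn}
A braiding $c_{X,Y}:X\otimes Y\to Y\otimes X$ of a unitary tensor category is \emph{self-adjoint} if $c_{X,Y}^*=c_{Y,X}$, and \emph{normal} if
$$c_{X,Y}^*\,c_{X,Y}=c_{Y,X}\,c_{Y,X}^*.$$
\end{defn}

Unitary braidings and self-adjoint braidings are normal.

Let $c$ be any braiding. A unitary tensor category has a pivotal structure, so there is a natural automorphism $\theta$ of the identity functor such that
$$m_{X,Y}:=c_{Y,X}c_{X,Y}=\theta_{X\otimes Y}(\theta_X\otimes\theta_Y)^{-1}.$$
If $X$ and $Y$ are simple then $m_{X,Y}$ is central in $\End(X\otimes Y)$. Hence $m$ is normal and commutes with all natural endomorphisms of the bifunctor $\otimes$. Let us set $J_{X,Y}:=c_{X,Y}^*c_{X,Y}$. From $c_{Y,X}=m_{X,Y}c_{X,Y}^{-1}$ we get
\begin{equation}\label{eq:JK}
c_{Y,X}\,c_{Y,X}^*=|m_{X,Y}|^2J_{X,Y}^{-1},
\end{equation}
so $c$ is normal iff $J=|m|$.

\begin{prop}\label{prop:normal}
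For every braiding $c$ of a unitary tensor category $\cC$ there is a monoidal structure on the identity functor of $\cC$ which transforms $c$ to a normal braiding.
\end{prop}
\begin{proof}
Let $\Delta:=c_{Y\otimes X,Z}(c_{X,Y}\otimes1)=c_{X,Z\otimes Y}(1\otimes c_{Y,Z})$. Computing $\Delta^*\Delta$ in two ways gives
$$(J_{X,Y}\otimes1)\,J_{X\otimes Y,Z}=(1\otimes J_{Y,Z})\,J_{X,Y\otimes Z}.$$
On each side the two factors commute, by naturality. So $\log J$ is an additive 2-cocycle, and so is $\log|m|$, being the coboundary of $\log|\theta|$. Put $\omega:=\log J-\log|m|$. Then $e^{\omega/4}$ is a monoidal structure on the identity functor.

By \eqref{eq:JK} we have $c_{X,Y}\,\omega_{X,Y}\,c_{X,Y}^{-1}=-\omega_{Y,X}$. The transformed braiding is therefore
$$\tilde c_{X,Y}=e^{\omega_{Y,X}/4}\,c_{X,Y}\,e^{-\omega_{X,Y}/4}=c_{X,Y}\,e^{-\omega_{X,Y}/2}.$$
Its square is still $m$, and $\tilde c^*\tilde c=Je^{-\omega}=|m|$.
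\end{proof}

Polar decompositions of monoidal structures were used in a similar way in \cite{Ga,R}.

If $c$ is normal, we write
\begin{equation}\label{eq:polar}
t:=\log J,\qquad \sigma:=c\,e^{-t/2},\qquad u_{X,Y}:=\sigma_{Y,X}\sigma_{X,Y}.
\end{equation}
Then $t$ is self-adjoint, $\sigma$ is unitary, $\sigma_{X,Y}t_{X,Y}=t_{Y,X}\sigma_{X,Y}$, and $m=ue^t$ is the polar decomposition of $m$. The braiding $c$ is self-adjoint iff $u=1$.

For any braiding $c$ there is a second braiding $c'_{X,Y}:=c_{Y,X}^*$. Each object $X$ thus gives two objects $(X,c)$ and $(X,c')$ of the Drinfeld center of $\cC$. The double braiding of $(X,c)$ with $(Y,c')$ in the center is $c'_{Y,X}c_{X,Y}=J_{X,Y}$. In particular,
\begin{equation}\label{eq:center}
J_{X,Y}\text{ is an endomorphism of }(X,c)\otimes(Y,c').
\end{equation}

\begin{prop}\label{prop:commute}
If $c$ is normal then $t_{X,Y}\otimes1$ commutes with $1\otimes u_{Y,Z}$, and $u_{X,Y}\otimes1$ commutes with $1\otimes t_{Y,Z}$.
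\end{prop}
\begin{proof}
Each of the three maps $X\otimes Y\otimes Z\to Z\otimes X\otimes Y$
$$(c_{X,Z}\otimes1)(1\otimes c_{Y,Z}),\quad(c_{X,Z}\otimes1)(1\otimes c'_{Y,Z}),\quad(c'_{X,Z}\otimes1)(1\otimes c'_{Y,Z})$$
intertwines $J_{X,Y}\otimes1$ with $1\otimes J_{X,Y}$. For the outer two this is the naturality of $c$ and $c'$, and for the middle one it is \eqref{eq:center}. Comparing the first two maps and using $(c'_{Y,Z})^{-1}c_{Y,Z}=u_{Y,Z}$ we get the first claim. Comparing the last two and using $c_{X,Z}(c'_{X,Z})^{-1}=u_{Z,X}$ we get the second.
\end{proof}

\section{Drinfeld categories}

For an operator $A$ we write $\hat A:=A/2\pi i$. Let $A$ and $B$ be self-adjoint operators on a finite-dimensional Hilbert space. The equation
\begin{equation}\label{eq:KZ}
\frac{dF}{dz}=\Bigl(\frac{\hat A}{z}+\frac{\hat B}{z-1}\Bigr)F
\end{equation}
has purely imaginary exponents, so there are no resonances. It has unique solutions on $(0,1)$ of the form
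$$F_0=(1+O(z))\,z^{\hat A},\qquad F_1=(1+O(1-z))\,(1-z)^{\hat B},$$
with the first factors holomorphic at $0$ and at $1$ respectively. Both solutions are unitary on $(0,1)$. The \emph{KZ associator} is the unitary operator
$$\Phi(A,B):=F_1^{-1}F_0.$$

Let $\mathcal P$ be the groupoid whose objects are the twelve bracketed orderings of $1,2,3$ and whose morphisms are braids. It is generated by rebracketings $(ij)k\to i(jk)$ and by positive exchanges of two factors. The hexagon equations hold in $\mathcal P$, and any three objects of a braided category give a representation of $\mathcal P$.

\begin{thm}[\cite{D1,D2}]\label{thm:Drinfeld}
Let $T_{ij}=T_{ji}$ $(1\le i\ne j\le n)$ be self-adjoint operators such that $[T_{ij},T_{ik}+T_{jk}]=0$ and $[T_{ij},T_{kl}]=0$ for distinct indices. If $n=3$, we get a representation of $\mathcal P$ by assigning $\Phi(T_{ij},T_{jk})$ to $(ij)k\to i(jk)$, $e^{T_{ij}/2}$ to the exchange of $i$ with $j$, and $e^{(T_{ik}+T_{jk})/2}$ to the exchange of $ij$ with $k$ in either order. If $n=4$ then
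\begin{multline*}
\Phi(T_{12},T_{23}+T_{24})\,\Phi(T_{13}+T_{23},T_{34})\\
=\Phi(T_{23},T_{34})\,\Phi(T_{12}+T_{13},T_{24}+T_{34})\,\Phi(T_{12},T_{23}).
\end{multline*}
\end{thm}

Drinfeld states these identities for formal series. They hold for self-adjoint operators since $\Phi(sA,sB)$ is real analytic in $s\in\R$; see also \cite{NT1}.

For symmetric categories the following notion is due to Cartier \cite{C}.

\begin{defn}
Let $\cC_0$ be a unitary tensor category with a unitary braiding $\sigma$. An \emph{infinitesimal braiding} is a natural self-adjoint $t_{X,Y}\in\End(X\otimes Y)$ with these properties:
\begin{itemize}
\item $\sigma_{X,Y}t_{X,Y}=t_{Y,X}\sigma_{X,Y}$.
\item For any $X_1,X_2,X_3$, each of their twelve bracketed products carries endomorphisms $t_{12},t_{13},t_{23}$ (with $t_{ji}:=t_{ij}$), which are preserved by all associativity constraints and braidings. On $(X_i\otimes X_j)\otimes X_k$ they satisfy
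$$t_{ij}=t_{X_i,X_j}\otimes1,\qquad t_{ik}+t_{jk}=t_{X_i\otimes X_j,X_k}.$$
\end{itemize}
The \emph{Drinfeld category} $\cC_0^t$ is $\cC_0$ with the braiding $\sigma e^{t/2}$ and with the associativity constraint $\alpha\circ\Phi(t_{12},t_{23})$, where $\alpha$ is the constraint of $\cC_0$.
\end{defn}

The hexagon equations for $\cC_0^t$ follow from Theorem \ref{thm:Drinfeld}, as $t_{ij}$ commutes with $t_{ik}+t_{jk}$ by naturality. On a product of four objects $t_{13}$ commutes with $t_{24}$, as we see by braiding $X_2$ past $X_3$. If we define $t_{14}$ to be minus the sum of the other five operators, all the relations of Theorem \ref{thm:Drinfeld} hold, and we get the pentagon equation. The new associativity constraint is unitary and the new braiding is normal.

The existence of conjugates in $\cC_0^t$ follows from the next proposition. The argument is that of the statistics parameter \cite{DHR}, and a more general result is in \cite{EP}.

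\begin{prop}\label{prop:rigid}
Let a braided category satisfy all the axioms of a unitary tensor category except possibly the existence of conjugates. If it is semisimple and has the fusion rules of a unitary tensor category, then conjugates exist.
\end{prop}
\begin{proof}
We may suppose that the category is strict. Let $X$ be simple. By the fusion rules there is a simple $\bar X$ such that $\Hom(\one,\bar X\otimes X)$ and $\Hom(\one,X\otimes\bar X)$ are one-dimensional. Let $R$ and $\bar R$ be isometries spanning them, and let $\lambda$ be the scalar $(\bar R^*\otimes1)(1\otimes R)\in\End X$. If $\lambda\neq0$, we rescale $\bar R$ so that $\lambda=1$. The scalar $e=(1\otimes\bar R^*)(R\otimes1)$ then satisfies $(e\otimes1)R=R$, so $e=1$ and $\bar X$ is conjugate to $X$.

Suppose that $\lambda=0$. Define $\varphi:\End(X^{\otimes n})\to\End(X^{\otimes(n-1)})$ by
$$\varphi(T)=(R^*\otimes1)(1\otimes T)(R\otimes1).$$
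It satisfies $\varphi(1)=1$ and $\varphi((1\otimes S)T(1\otimes S'))=S\varphi(T)S'$. By naturality
$$\varphi(c_{X,X})=(R^*c_{\bar X,X}^{-1}\otimes1)(1\otimes R),$$
which is a multiple of $\lambda$ and so vanishes. Using the reverse braiding we also get $\varphi(c_{X,X}^{-1})=0$.

Let $c_i$ be the braiding of the factors $i$ and $i+1$, and let $b_j=c_{j-1}\cdots c_1$, $b_1=1$. For $j<k$ the braid relations give $b_j^{-1}b_k=b_k\,c_2^{-1}\cdots c_j^{-1}$, a word containing $c_1$ exactly once. Hence $\varphi(b_j^{-1}b_k)=\delta_{jk}$ for all $j,k$. Define $B_1=\{1\}$ and $B_n=\{b_j(1\otimes b):1\le j\le n,\ b\in B_{n-1}\}$. By induction $\varphi^n(b^{-1}b')=\delta_{bb'}$ for the $n!$ braids in $B_n$, and so $\dim\End(X^{\otimes n})\ge n!$. This is impossible: in a unitary tensor category $\dim\End(X^{\otimes n})\le d(X)^{2n}$, where $d$ is the dimension function.
\end{proof}

\begin{example}\label{ex:G}
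Let $G$ be a compact group and $k\in G$ a central element with $k^2=1$. Let $\Rep(G,k)$ be the category of finite-dimensional unitary representations of $G$, with the flip modified by the sign rule for the $\mathbb Z/2$-grading given by $k$. If $G$ is a Lie group with (real) Lie algebra $\g$, any $t\in(S^2\g)^G$ is an infinitesimal braiding. For a general $G$ we write $(S^2\g)^G$ for the inverse limit of these spaces over the Lie quotients of $G$.

The Drinfeld category $\Rep(G,k)^t$ has a self-adjoint braiding. If $G$ is a connected simple Lie group and $k=1$, it is unitarily equivalent to the representation category of the Drinfeld--Jimbo quantum group $G_q$, where $q>0$ and $\log q$ is proportional to $t$ \cite{KL,NT1}.
\end{example}

\section{A Riemann--Hilbert problem}

We shall use Deligne's extension of flat bundles \cite{De} in a simple case. Let $\bar S$ be a smooth projective curve or surface, let $D=\bigcup D_i$ be a divisor with simple normal crossings, and let $L$ be a local system on $\bar S\setminus D$. Suppose that the monodromy around each $D_i$ is diagonalizable with positive eigenvalues. We write holomorphic sections in a multivalued flat frame, so that continuation along a loop multiplies a section by the inverse of the monodromy.

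Near a point where $D$ is given by $\prod u_j=0$, the monodromies are $e^{\tau_j}$, where the $\tau_j$ are commuting diagonalizable operators with real eigenvalues. We extend $L\otimes\mathcal O$ to a vector bundle $E$ on $\bar S$ whose local sections are
\begin{equation}\label{eq:local}
s=\prod u_j^{-\hat\tau_j}\cdot f,\qquad f\text{ holomorphic}.
\end{equation}
Since the exponents are purely imaginary, these are exactly the sections that are bounded on sectors. The connection has logarithmic poles, with residues $\Gamma_j=-\hat\tau_j$. The class $c_1(E)=-\sum\tr\Gamma_i\,[D_i]$ is both real and purely imaginary, so it vanishes. The dual bundle $E^\vee$ is the extension of the dual local system.

Let now $P$ and $Q$ be self-adjoint operators on a Hilbert space $V$ of dimension $r<\infty$, and let $U=\C\setminus((-\infty,0]\cup[1,\infty))$.

\begin{defn}
$\cH(P,Q)$ is the space of bounded holomorphic maps $s:U\to V$ such that $f_0:=z^{\hat P}s$ extends holomorphically across $(-\infty,0]$ and $f_1:=(1-z)^{\hat Q}s$ extends holomorphically across $[1,\infty)$.
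\end{defn}

\begin{thm}\label{thm:RH}
The maps $s\mapsto f_0(0)$ and $s\mapsto f_1(1)$ are isomorphisms $\cH(P,Q)\to V$. The operator
$$a(P,Q):f_0(0)\mapsto f_1(1)$$
is the only unitary operator $a$ on $V$ satisfying
\begin{equation}\label{eq:a}
a\circ\Phi(P,a^{-1}Qa)=1.
\end{equation}
\end{thm}
\begin{proof}
Consider the local system on $\mathbb P^1\setminus\{0,1,\infty\}$ with monodromies $e^P$ and $e^Q$ around $0$ and $1$. Its monodromy around $\infty$ is conjugate to the inverse of the positive operator $e^{P/2}e^Qe^{P/2}$. We thus have the extension $E$, and $\cH(P,Q)=H^0(E)$. As $\deg E=0$, the Riemann--Roch theorem gives $\dim\cH(P,Q)\ge r$.

For $s,s'\in\cH(P,Q)$ consider the bounded holomorphic function
$$g(z)=\la s(\bar z),s'(z)\ra$$
on $U$; our inner products are antilinear in the first argument. Since $(\bar z^{-\hat P})^*=z^{\hat P}$, we have $g(z)=\la f_0(\bar z),f_0'(z)\ra$, and similarly $g(z)=\la f_1(\bar z),f_1'(z)\ra$. So $g$ is entire, and hence constant. In particular
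$$\|f_0(0)\|=\|s(x)\|=\|f_1(1)\|\qquad(0<x<1).$$
Both evaluation maps are therefore injective. By the dimension count they are bijective, and $a:=a(P,Q)$ is unitary.

Let $S:U\to\End V$ be the function such that $Sv\in\cH(P,Q)$ has $f_0(0)=v$. We have just seen that $S(\bar z)^*S(z)=1$, so $F:=S^{-1}$ exists and is bounded. Crossing a cut multiplies $S$ on the left by a constant matrix, so
$$\frac{dF}{dz}\,F^{-1}=-S^{-1}\frac{dS}{dz}$$
is single-valued. It has simple poles at $0$ and $1$ with residues $\hat P$ and $a^{-1}\hat Qa$, and it is $O(1/z)$ at infinity by the Cauchy estimates. Thus $F$ solves \eqref{eq:KZ} with $A=P$ and $B=a^{-1}Qa$. Its behaviour at $0$ and $1$ shows that $F=F_0=F_1a^{-1}$, which is \eqref{eq:a}.

Conversely, let a unitary $b$ satisfy \eqref{eq:a}, and let $F_0$ be the solution of \eqref{eq:KZ} for $A=P$, $B=b^{-1}Qb$. The residue at infinity is skew-adjoint, so $F_0^{-1}$ is bounded on $U$. Near $1$ we have
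$$F_0^{-1}=bF_1^{-1}=(1-z)^{-\hat Q}\,b\,(1+O(1-z)).$$
So $F_0^{-1}v\in\cH(P,Q)$, with $f_0(0)=v$ and $f_1(1)=bv$, and hence $b=a$.
\end{proof}

A linear map intertwining $(P,Q)$ with $(P',Q')$ sends $\cH(P,Q)$ to $\cH(P',Q')$, so it intertwines $a(P,Q)$ with $a(P',Q')$. By the bicommutant theorem $a(P,Q)$ lies in the unital algebra generated by $P$ and $Q$. We can therefore define $a(P,Q)$ in any finite-dimensional $C^*$-algebra. It is preserved by unital $*$-homomorphisms, as we see by applying the same remark to a direct sum of two representations. Clearly $a(0,0)=1$.

\begin{rem}
Comparing the monodromies at infinity we see that $e^{P/2}e^Qe^{P/2}$ is conjugate to $\exp(P+a^{-1}Qa)$. The existence of a unitary with this property is Thompson's exponential formula, see \cite{AMW}. A Hermitian Riemann--Hilbert correspondence for Stokes matrices appears in \cite{Bo}.
\end{rem}

\section{The pentagon equation}

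Let $\PB_n$ be the pure braid group. For an interval $I\subset\{1,\dots,n\}$ let $\gamma_I\in\PB_n$ be the full twist of the strands in $I$. We recall that $\PB_3$ is the product of the free group on $\gamma_{12},\gamma_{23}$ with the center $\la\gamma_{123}\ra$, and that $\PB_4=N\rtimes\PB_3$, where $N$ is the free group on
\begin{equation}\label{eq:N}
\gamma_{34},\qquad\gamma_{234}\gamma_{23}^{-1},\qquad\gamma_{1234}\gamma_{123}^{-1}.
\end{equation}
These are the loops of the fourth strand around the blocks $3$, $23$ and $123$.

\begin{thm}\label{thm:pentagon}
Let $\PB_4$ act on a finite-dimensional Hilbert space $V$ so that for $I=12,123,23,234,34$ the twist $\gamma_I$ acts by $e^{\tau_I}$, with $\tau_I$ self-adjoint. Then
\begin{multline}\label{eq:pentagon}
a(\tau_{12},\tau_{234}-\tau_{34})\;a(\tau_{123}-\tau_{12},\tau_{34})\\
=a(\tau_{23},\tau_{34})\;a(\tau_{123}-\tau_{23},\tau_{234}-\tau_{23})\;a(\tau_{12},\tau_{23}).
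\end{multline}
\end{thm}
\begin{proof}
Let $S=M_{0,5}$ be the space of configurations $(0,x,y,1)$ of four distinct points in $\C$. Then $\PB_4=\pi_1(S)\times\la\gamma_{1234}\ra$, and $\pi_1(S)$ is generated by the five twists in the statement. We get a local system on $S$, with the fiber $V$ over the real triangle $\Omega=\{0<x<y<1\}$.

Let $\bar S$ be $\mathbb P^1\times\mathbb P^1$ blown up at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Its boundary $\bar S\setminus S$ consists of ten rational curves. The closure of $\Omega$ is a pentagon, whose sides lie on the five curves $D_I$ where the points labelled by $I$ collide. The loop around $D_I$ is $\gamma_I$. The form
$$\frac{dx\wedge dy}{x(y-x)(1-y)}$$
has no zeros and has simple poles exactly on these five curves, so the canonical divisor is $K=-\sum D_I$.

Near each $D_I$ we use the coordinates $(\nu,z)$ from the following table. The curve $D_I$ is given by $\nu=0$, and it meets the other boundary curves at $z=0,1,\infty$. The loops around $z=0$ and $z=1$ at constant $\nu$ act by $e^P$ and $e^Q$, where $P$ and $Q$ commute with $\tau_I$.
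$$
\begin{array}{c|c|c|c|c|c|c}
I&\nu&z&P&Q&z=0&z=1\\ \hline
12&x&y&\tau_{123}-\tau_{12}&\tau_{34}&v_1&v_5\\
34&1-y&x&\tau_{12}&\tau_{234}-\tau_{34}&v_5&v_4\\
123&y&x/y&\tau_{12}&\tau_{23}&v_1&v_2\\
23&y-x&x&\tau_{123}-\tau_{23}&\tau_{234}-\tau_{23}&v_2&v_3\\
234&1-x&\frac{y-x}{1-x}&\tau_{23}&\tau_{34}&v_3&v_4
\end{array}
$$
The last two columns name the vertices of the pentagon.

Each of the remaining five boundary curves meets one $D_I$ at $z=\infty$. Its monodromy is conjugate to $(e^Pe^Q)^{-1}e^{n\tau_I}$ for some integer $n$, so it is diagonalizable with positive eigenvalues. We thus have the extension $E$ on $\bar S$, of rank $r=\dim V$, with $c_1(E)=0$.

Let us show that $\on{ch}_2(E)=0$. Denote the ten curves by $D_i$ and the residues by $\Gamma_i$. By \cite[Appendix B]{EV},
$$2\on{ch}_2(E)=\sum_{i,j}\tr(\Gamma_i\Gamma_j)\,D_i\cdot D_j.$$
Fix $i$ and choose a cross-ratio $\nu$ with the divisor $D_i+\sum_{j\neq i}n_jD_j$. Then $D_i^2=-\sum_{j\ne i}n_j\,D_i\cdot D_j$. Let $E_\lambda\subset E|_{D_i}$ be the eigenbundle of $\Gamma_i$ for an eigenvalue $\lambda$. By \eqref{eq:local}, $\nabla-\lambda\,d\nu/\nu$ induces a logarithmic connection on $E_\lambda$, with the residue $\Gamma_j-n_j\lambda$ at $D_i\cap D_j$. The residue theorem gives
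$$-\deg E_\lambda=\sum_j\tr(\Gamma_j|_{E_\lambda})\,D_i\cdot D_j,$$
where the sum includes $j=i$. The left side is an integer and the right side is purely imaginary, so both vanish. Multiplying by $\lambda$ and summing over $\lambda$ and $i$ we get $\on{ch}_2(E)=0$. Since $\bar S$ is rational, the Riemann--Roch theorem now says that $\chi(E)=r$.

Next we use positivity. For $s\in H^0(E)$ consider the function $g(p)=\la s(\bar p),s(p)\ra$, which is holomorphic near $\Omega$. Complex conjugation fixes $\Omega$ and inverts each $\gamma_I$. Continuation along $\gamma_I$ thus multiplies $s(p)$ by $e^{-\tau_I}$ and $s(\bar p)$ by $e^{\tau_I}$, and does not change $g$. So $g$ is single-valued on $S$. It is bounded near the boundary, and hence constant. This means that $\|s\|$ is constant on $\Omega$. In particular, a section of $E$ which vanishes at one point of the closed pentagon is zero.

The same applies to $E^\vee$. Therefore $H^2(E)^*=H^0(E^\vee\otimes K)=0$ and $\dim H^0(E)\geq\chi(E)=r$. It follows that evaluation at any vertex of the pentagon is an isomorphism from $H^0(E)$ to the fiber of $E$.

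Finally we restrict a section $s\in H^0(E)$ to the sides. For each row of the table let
$$s_I(z):=\lim_{\nu\to0^+}\nu^{\hat\tau_I}s(\nu,z),\qquad z\in U,$$
where $s$ is continued from $\Omega$. The local form \eqref{eq:local} at the three crossing points shows that $s_I\in\cH(P,Q)$. Its values $f_0(0)$ and $f_1(1)$ are the limits of $\nu^{\hat\tau_I}z^{\hat P}s$ and of $\nu^{\hat\tau_I}(1-z)^{\hat Q}s$ at the two vertices of the side.

The two sides meeting at a vertex give the same limit there. Indeed, at $v_1,v_3,v_4,v_5$ the two prefactors are equal, and at $v_2$ their ratio is $(x/y)^{\hat\tau_{123}-\hat\tau_{23}}$, which tends to $1$. We thus get vectors $s(v_1),\dots,s(v_5)\in V$, and for each row of the table $a(P,Q)$ sends the vector at $z=0$ to the vector at $z=1$. Both sides of \eqref{eq:pentagon} therefore send $s(v_1)$ to $s(v_4)$. Since $s(v_1)$ can be any vector of $V$, they are equal.
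\end{proof}

\section{The classical limit of a braided category}

Let $\cC$ be a strict unitary tensor category with a normal braiding $c$, and let $t,\sigma,u$ be given by \eqref{eq:polar}. For objects $X_1,\dots,X_n$ let $\rho$ be the action of $\PB_n$ on $X_1\otimes\dots\otimes X_n$. If $I$ is an interval and $X_I$ is the corresponding product, then $\rho(\gamma_I)$ is $\theta_{X_I}(\bigotimes_{i\in I}\theta_{X_i})^{-1}$, tensored with identities. We write its polar decomposition as
$$\rho(\gamma_I)=e^{\tau_I}u_I.$$
If $I$ is the union of consecutive intervals $I'$ and $I''$, then
\begin{equation}\label{eq:split}
\tau_I=\tau_{I'}+\tau_{I''}+t_{X_{I'},X_{I''}},\qquad u_I=u_{I'}\,u_{I''}\,u_{X_{I'},X_{I''}}.
\end{equation}

Every $u_I$ commutes with every $\tau_{I'}$. For nested or disjoint intervals this is naturality, and for overlapping intervals it follows from \eqref{eq:split} and Proposition \ref{prop:commute}. The next statement is a close relative of Brugui\`eres' pure braid representations coming from a pair of braidings \cite{Br}.

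\begin{prop}\label{prop:positive}
For $n=3$ and $n=4$ there is a representation $\rho_+$ of $\PB_n$ with $\rho_+(\gamma_I)=e^{\tau_I}$ for all intervals $I$. For $n=3$ we have $\rho=\rho_+\rho_u$, where $\rho_u$ is a unitary representation commuting with all $\tau_I$.
\end{prop}
\begin{proof}
For $n=3$ both $\gamma_I\mapsto e^{\tau_I}$ and $\gamma_I\mapsto u_I$ are representations, since the only relations in $\PB_3$ say that $\gamma_{123}$ is central.

For $n=4$ let $\rho'$ be the action of $\PB_4$ on the object
$$(X_1,c)\otimes(X_2,c)\otimes(X_3,c)\otimes(X_4,c')$$
of the Drinfeld center. It agrees with $\rho$ on $\PB_3$. The generators \eqref{eq:N} of $N$ act by the double braidings $J_{X_I,X_4}$, i.e.\ by
$$e^{\tau_{34}},\qquad e^{\tau_{234}-\tau_{23}},\qquad e^{\tau_{1234}-\tau_{123}}.$$
These operators commute with all $u_I$. For $\gamma\in\PB_3$, conjugation by $\rho'(\gamma)$ and conjugation by $\rho_+(\gamma)$ therefore agree on $\rho'(N)$. Hence $\rho'|_N$ and $\rho_+|_{\PB_3}$ combine to a representation of $N\rtimes\PB_3$, and it has the required values.
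\end{proof}

The main result of the paper is the following. By Proposition \ref{prop:normal} it applies, up to a braided equivalence, to every braiding of a unitary tensor category.

\begin{thm}\label{thm:main}
Let $\cC$ be a unitary tensor category with a normal braiding $c=\sigma e^{t/2}$. There is a unique unitary associativity constraint for the tensor product of $\cC$, making it a unitary tensor category $\cC_0$, such that $\sigma$ is a braiding of $\cC_0$, $t$ is an infinitesimal braiding, and
$$\cC=\cC_0^t.$$
The category $\cC_0$ is symmetric iff $c$ is self-adjoint. Unitary braided monoidal functors $\cC\to\cC'$ between two such categories are the same as unitary braided monoidal functors $\cC_0\to\cC_0'$ preserving $t$.
\end{thm}
\begin{proof}
We may suppose that $\cC$ is strict. The equality $\cC=\cC_0^t$ is then Equation \eqref{eq:a}. By Theorem \ref{thm:RH} the new constraint has to be
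$$a_{X,Y,Z}:=a(t_{X,Y}\otimes1,\,1\otimes t_{Y,Z}):(X\otimes Y)\otimes Z\to X\otimes(Y\otimes Z).$$
This is a natural unitary isomorphism, and $a_{X,\one,Z}=a(0,0)=1$.

We shall check identities between morphisms on the Hilbert spaces $\Hom(W,-)$, where $W$ is the product of the objects involved; morphisms act on these spaces faithfully and compatibly with $*$. By \eqref{eq:split}, the pentagon equation for $a$ is Equation \eqref{eq:pentagon}. It holds by Theorem \ref{thm:pentagon} applied to $\rho_+$.

Let us prove the hexagon equations. Fix $X_1,X_2,X_3$. For an object $p$ of $\mathcal P$ let $V_p=\Hom(W,X_p)$, where $X_p$ is the corresponding product, and let $\rho$ be the representation of $\mathcal P$ on these spaces given by $\cC$. On $V_{p_0}$, where $p_0=(12)3$, define the self-adjoint operators
$$T_{12}=\tau_{12},\qquad T_{23}=a^{-1}\tau_{23}\,a,\qquad T_{13}=\tau_{123}-T_{12}-T_{23},$$
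with $a=a(\tau_{12},\tau_{23})$. They lie in the algebra generated by the $\tau_I$, so they commute with their sum $\tau_{123}$ and with $\rho_u$. Let $\kappa$ be the representation of $\mathcal P$ on $V_{p_0}$ given by Theorem \ref{thm:Drinfeld}. Since $\Phi(T_{12},T_{23})=a^{-1}$, it sends $\gamma_{12},\gamma_{23},\gamma_{123}$ to $e^{\tau_{12}},e^{\tau_{23}},e^{\tau_{123}}$. So $\kappa=\rho_+$ on $\on{Aut}(p_0)=\PB_3$.

For a braid $\beta:p_0\to p$ set
$$\epsilon(\beta):=\rho(\beta)\kappa(\beta)^{-1}:V_{p_0}\to V_p.$$
If $\gamma\in\PB_3$ then $\epsilon(\beta\gamma)=\epsilon(\beta)\rho_u(\gamma)$. Hence the operators
$$T^p_{ij}:=\epsilon(\beta)\,T_{ij}\,\epsilon(\beta)^{-1},\qquad\upsilon(\delta):=\epsilon(\delta\beta)\,\epsilon(\beta)^{-1}\quad(\delta:p\to p')$$
do not depend on $\beta$. By construction $\upsilon$ is a representation of $\mathcal P$, it intertwines $T^p_{ij}$ with $T^{p'}_{ij}$, and
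\begin{equation}\label{eq:upsilon}
\upsilon(\delta)=\rho(\delta)\,\kappa^p(\delta)^{-1},
\end{equation}
where $\kappa^p$ is $\kappa$ with $T^p_{ij}$ in place of $T_{ij}$. If $\delta$ is a loop then $\upsilon(\delta)$ is conjugate to a unitary operator.

We now compute $\upsilon$ on the generators. Let $\delta$ be the exchange of two factors $A$ and $B$ of $X_p$. Then $\kappa^p(\delta)=e^{T/2}$, where $T$ is $T^p_{ij}$ or $T^p_{ik}+T^p_{jk}$. Apply \eqref{eq:upsilon} to the loop $\delta^2$ which exchanges the two factors twice. We get
$$u_{A,B}\,e^{t_{A,B}}=\upsilon(\delta^2)\,e^{T}.$$
Each side is a product of two commuting diagonalizable operators, the first with unimodular and the second with positive eigenvalues. Such a factorization is unique. So
\begin{equation}\label{eq:Tt}
T=t_{A,B},\qquad\upsilon(\delta)=c_{A,B}\,e^{-t_{A,B}/2}=\sigma_{A,B}.
\end{equation}

If $\delta:p\to p'$ is the rebracketing $(ij)k\to i(jk)$, then
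$$\upsilon(\delta)=\Phi(T^p_{ij},T^p_{jk})^{-1}=\Phi(T^{p'}_{ij},T^{p'}_{jk})^{-1}.$$
Moving from $p_0$ along the generators, we see by induction that all $T^p_{ij}$ are self-adjoint and that $\upsilon$ is unitary. By \eqref{eq:Tt} we have $T^p_{ij}=t_{X_i,X_j}\otimes1$ and $T^{p'}_{jk}=1\otimes t_{X_j,X_k}$. So $\upsilon(\delta)$ is a unitary solution of \eqref{eq:a} for this pair of operators, and Theorem \ref{thm:RH} gives $\upsilon(\delta)=a_{X_i,X_j,X_k}$.

We have shown that $a$ and $\sigma$ define a representation of $\mathcal P$, so they satisfy both hexagon equations. The operators $T^p_{ij}$ are given by morphisms and are preserved by $a$ and $\sigma$. Together with \eqref{eq:Tt} this says that $t$ is an infinitesimal braiding. Conjugates in $\cC_0$ exist by Proposition \ref{prop:rigid}. The category $\cC_0$ is symmetric iff $u=1$, i.e.\ iff $c$ is self-adjoint.

Finally, a unitary functor with a unitary tensor structure preserves $c$ iff it preserves both $\sigma$ and $t$. The functions $a$ and $\Phi$ commute with unital $*$-homomorphisms. Such a functor is therefore compatible with the associativity constraints of $\cC$ and $\cC'$ iff it is compatible with those of $\cC_0$ and $\cC_0'$.
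\end{proof}

\begin{rem}
The theorem provides the missing parameter: $\cC$ is the member $\hbar=1$ of the canonical family $\cC_0^{\hbar t}$, $\hbar\in\R$. If $\cC_0$ is the representation category of a compact Lie group, the Taylor expansion of this family at $\hbar=0$ is the braided monoidal structure used in \cite{SV}, for the KZ associator.
\end{rem}

\section{Reconstruction of compact groups}

We first recall the symmetric case.

\begin{thm}[\cite{DR}, see also \cite{Mu}]\label{thm:oldDR}
A unitary tensor category with a unitary symmetric braiding is unitarily equivalent to $\Rep(G,k)$ for some compact group $G$ and central $k\in G$ with $k^2=1$. Every unitary symmetric equivalence between two categories of this form is isomorphic to one induced by an isomorphism of the pairs $(G,k)$.
\end{thm}

\begin{thm}\label{thm:DR}
Let $\cC$ be a unitary tensor category with a self-adjoint braiding. Then there are a compact group $G$, a central $k\in G$ with $k^2=1$, an element $t\in(S^2\g)^G$, and a unitary braided equivalence
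$$\cC\simeq\Rep(G,k)^t.$$
The triple $(G,k,t)$ is unique up to isomorphism, and every such triple occurs.
\end{thm}
\begin{proof}
By Theorems \ref{thm:main} and \ref{thm:oldDR} we have $\cC\simeq\Rep(G,k)^t$ for some infinitesimal braiding $t$ of $\Rep(G,k)$. We need to check that $t\in(S^2\g)^G$. Restricting to the representations of a Lie quotient, we may suppose that $G$ is a Lie group.

By naturality $t$ is an element of $\prod\End X\otimes\End Y$, the product being over pairs of irreducible representations. It commutes with $k\otimes1$ and $1\otimes k$, so the sign rule plays no role in the axioms. They say that $t$ is symmetric, $G$-invariant, and primitive in each factor:
$$(\Delta\otimes1)t=t_{13}+t_{23},\qquad(1\otimes\Delta)t=t_{12}+t_{13}.$$
A skew-adjoint primitive element of $\prod\End X$ exponentiates to a one-parameter subgroup of $G$, by Tannaka duality. The primitive elements thus form the space $\g_\C$, and $t\in\g_\C\otimes\g_\C$. Since $t$ is self-adjoint, it is real.

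Uniqueness follows from the last statements of Theorems \ref{thm:main} and \ref{thm:oldDR}, and existence from Example \ref{ex:G}.
\end{proof}

\begin{example}
A unitary tensor category with a self-adjoint braiding has the fusion rules of a compact group. This applies to the representations of any compact quantum group with an $R$-matrix satisfying $R^*=R_{21}$.
\end{example}

For an arbitrary braiding $c$ of a unitary tensor category $\cC$, let $\cS\subset\cC$ consist of the objects $Z$ such that $c_{Z,Y}=c_{Y,Z}^*$ for all $Y\in\cC$. These are the objects on which the two monoidal functors $X\mapsto(X,c)$ and $X\mapsto(X,c')$ agree, so $\cS$ is a tensor subcategory. By Theorem \ref{thm:DR} it is the Drinfeld category of a compact group. It carries all the non-unitarity of $c$, in the following sense.

\begin{thm}\label{thm:any}
Let $c$ be any braiding of a unitary tensor category $\cC$.
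\begin{enumerate}
\item For all $X,Y\in\cC$ there are $Z\in\cS$, $f:X\to X\otimes Z$ and $g:Z\otimes Y\to Y$ such that $c_{X,Y}^*c_{X,Y}=(1\otimes g)(f\otimes1)$.
\item If $\cS$ contains only multiples of $\one$, then $c$ is a unitary braiding multiplied by a positive bicharacter of the universal grading group of $\cC$.
\item Suppose that $\cC$ has no tensor subcategories other than $\cC$ and the multiples of $\one$. Then either $c$ is unitary, or $\cC\simeq\Rep G_q$ for a compact connected simple Lie group $G$ with trivial center and for some $q>0$, $q\neq1$.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq:center} and duality, $J_{X,Y}$ corresponds to a morphism
$$(\bar X\otimes X,c)\to(Y\otimes\bar Y,c')$$
in the Drinfeld center. Let $Z$ be its image in $\cC$. By naturality of $c$ and $c'$ we have $c_{Z,-}=c'_{Z,-}$, so $Z\in\cS$. The factorization through $Z$ gives (1).

In case (2) it follows that $J_{X,Y}$ is a scalar $j(X,Y)>0$ for simple $X$ and $Y$. The hexagon equation gives $J_{X,Y\otimes Y'}=j(X,Y)j(X,Y')$ for simple $X,Y,Y'$, and similarly in the first variable. So $j$ is a bicharacter of the universal grading group, and $j^{-1/2}c$ is a unitary braiding.

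In case (3) suppose first that $\cS$ is trivial. The objects $X$ with $J_{X,-}=1$ form a tensor subcategory, which contains $Y\otimes\bar Y$ for every simple $Y$. If it is all of $\cC$ then $c$ is unitary. Otherwise it is trivial. Then all simple objects are invertible, and $j$ embeds their group in a torsion-free group. As this group has no proper nontrivial subgroups, it is trivial, and $c$ is again unitary.

Suppose now that $\cS=\cC$. Then $\cC\simeq\Rep(G,k)^t$, where $G$ has no proper nontrivial closed normal subgroups. If $c$ is not unitary then $t\ne0$, so $G$ is a Lie group of positive dimension. It is therefore connected and simple with trivial center, and we conclude by Example \ref{ex:G}.
\end{proof}

\begin{example}
Let $G$ be a compact connected simple Lie group with trivial center, for instance $F_4$ or $E_8$. A category with the fusion rules of $G$ satisfies the hypothesis of (3), and a compact connected group is determined by its fusion rules \cite{Mc}. Hence every unitary tensor category with these fusion rules and with a non-unitary braiding is $\Rep G_q$.
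\end{example}

\end{document}
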